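\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\cS}{{\mathscr S}}
\newcommand{\cV}{{\mathscr V}}
\newcommand{\cX}{{\mathscr X}}
\newcommand{\gM}{{\mathfrak M}}
\newcommand{\ov}{\overline}
\newcommand{\rsa}{\rightsquigarrow}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sys}{sys}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
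\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Zariski dense entire curves on HK manifolds]
{Zariski dense entire curves on HK manifolds of Types $K3^{[n]}$ and $\Kum_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Campana predicts that every compact hyperk\"ahler (HK) manifold contains a Zariski dense entire curve. We prove this for every HK manifold $X$ of Type $K3^{[n]}$ or $\Kum_n$, projective or not, such that $H^{2,0}(X)\oplus H^{0,2}(X)$ contains no non-zero integral class of square at most $C_n$, where $C_n$ depends only on $n$. In particular the conjecture holds over a dense open subset of the base of every family of such manifolds with non-constant periods, for example of every moduli space of polarized ones. More precisely, we show that a bimeromorphic model of $X$ contains a Zariski dense, injectively immersed, Lagrangian copy of $\CC^n$.
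\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
An \emph{entire curve} in a complex manifold $X$ is a non-constant holomorphic map $\CC\to X$. A map to $X$ is \emph{Zariski dense} if its image lies in no proper closed analytic subset of $X$.

Let $X$ be a (compact, irreducible) hyperk\"ahler manifold, HK manifold for short. It is of \emph{Type $K3^{[n]}$}, respectively of \emph{Type $\Kum_n$}, if it is a deformation of the Hilbert scheme of $n$ points on a $K3$ surface, respectively of a generalized Kummer variety of dimension $2n$. We let $q_X$ be its Beauville-Bogomolov-Fujiki (BBF) form. The \emph{period} of $X$ is the oriented real plane
\begin{equation*}
\Pi(X):=\left(H^{2,0}(X)\oplus H^{0,2}(X)\right)\cap H^2(X;\RR),
\end{equation*}
on which $q_X$ is positive definite.

\begin{thm}\label{thm:curve}
Let $n\ge 2$. There exists a constant $C_n$ with the following property. If $X$ is a HK manifold of Type $K3^{[n]}$ or $\Kum_n$ such that
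\begin{equation}\label{noshort}
\{v\in\Pi(X)\cap H^2(X;\ZZ)\mid 0<q_X(v)\le C_n\}=\emptyset,
\end{equation}
then $X$ contains a Zariski dense entire curve.
\end{thm}

\begin{thm}\label{thm:lagr}
Let $X$ be as in Theorem~\ref{thm:curve}. There exist a HK manifold $X'$ bimeromorphic to $X$ and a holomorphic map $\Psi\colon\CC^n\to X'$ such that the following hold:
\begin{enumerate}
\item
$\Psi$ is an injective immersion.
\item
$\Psi$ is Zariski dense.
\item
The pull-back by $\Psi$ of the holomorphic symplectic form of $X'$ is zero.
\end{enumerate}
If $X$ is projective of Picard number $1$, one may take $X'=X$.
\end{thm}

\begin{crl}\label{crl:families}
Let $\cX\to B$ be a smooth family of HK manifolds of Type $K3^{[n]}$ or $\Kum_n$ over a connected complex manifold, with non-constant period map. There is a closed, nowhere dense, real analytic subset $B_0\subset B$ such that the conclusions of Theorems~\ref{thm:curve} and~\ref{thm:lagr} hold for $X_b$ whenever $b\notin B_0$.
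\end{crl}

\begin{rmk}
Hypothesis~\eqref{noshort} concerns classes of type $(2,0)+(0,2)$, not divisor classes. It holds in particular if $\Pi(X)$ contains no non-zero rational class. Corollary~\ref{crl:families} applies to locally complete families of polarized manifolds, of any degree and divisibility.
\end{rmk}

\begin{rmk}\label{rmk:limits}
Our results fall short of Campana's conjecture for all HK manifolds. We do not treat the other deformation types, and we do not know how to remove Hypothesis~\eqref{noshort} in general (but see Remark~\ref{rmk:divone}). The constant $C_n$ comes from a compactness argument and is not explicit. We do not claim that our entire curves are dense in the classical topology.
\end{rmk}

\subsection{Background and motivation}
Campana~\cite{Cam04} has conjectured that a compact K\"ahler manifold contains a Zariski dense entire curve if and only if it is special. Manifolds with trivial canonical bundle are special, and HK manifolds are one of the three kinds of building blocks of such manifolds.

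Several weaker statements are known. Campana~\cite{Cam92} found an entire curve in some member of each twistor family. Verbitsky~\cite{Ver15,Ver17} described the orbit closures of the monodromy group in the period domain, and deduced that HK manifolds of the known deformation types are not hyperbolic. Kamenova, Lu and Verbitsky~\cite{KLV}, and then Kamenova and Lehn~\cite{KL}, proved that their Kobayashi pseudometric vanishes. These arguments pass from special manifolds to general ones by taking limits. Entire curves obtained in this way come from Brody's lemma, and there is no control on their Zariski closure: on a projective manifold they might be rational curves.

For surfaces much more is known. Buzzard and Lu~\cite{BuLu} proved that projective $K3$ surfaces which are elliptic or Kummer are dominated by $\CC^2$, and according to the recent preprint~\cite{OAI} every $K3$ surface is an Oka manifold. A dense entire curve in $S^n$ gives one in $S^{[n]}$. However Hilbert schemes form a countable union of hypersurfaces in moduli, and the projective ones have Picard number at least $2$. We know of no earlier construction of Zariski dense entire curves which applies to all polarized families in some dimension $2n\ge 4$. A very general member of such a family has no Lagrangian fibration and only finitely many birational automorphisms.

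Our curves are stable manifolds. Cantat~\cite{Can} used stable manifolds of automorphisms of $K3$ surfaces as a source of transcendental entire curves. We replace the iterates of an automorphism by a sequence of identifications of $X$ with members of a compact family. The point of view that a manifold without automorphisms still carries dynamics, coming from a flow on a moduli space, may be found in~\cite{Fil}. The local tools are classical: crossings are a form of the crossed mappings of Hubbard and Oberste-Vorth~\cite{HOV}, and the parametrization by $\CC^n$ follows Rosay-Rudin~\cite{RR} and Wold~\cite{Wold}. Choosing at each step a map which keeps a parameter in a compact set is reminiscent of the blenders of Bonatti and D\'iaz~\cite{BD}.

\subsection{Outline of the proofs}
Let $A=\CC^2/\Lambda$ be a complex torus, and let $M(A)$ be either $\Km(A)^{[n]}$ or the generalized Kummer manifold $K_n(A)$. Away from its exceptional divisors $M(A)$ is a free quotient of an open subset of $A^n$, and hence it has linear coordinate charts. The map
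\begin{equation*}
\gamma_{\lambda,t}(z,w):=(z/\lambda,\ \lambda(w-tz))
\end{equation*}
defines an isomorphism $M(\CC^2/\Lambda)\to M(\CC^2/\gamma_{\lambda,t}\Lambda)$. For large $\lambda$ it contracts $n$ directions and expands $n$ directions. By the non-divergence theorem of Kleinbock and Margulis one may choose $t$ so that $\gamma_{\lambda,t}\Lambda$ lies in a fixed compact set of lattices. Thus the process can be repeated forever.

These isomorphisms extend to small deformations of $M(A)$. The key point is that they preserve the component $\eta$ of the period along the exceptional classes, and $\eta$ measures the distance from the manifolds $M(A)$. Hence a deformation $X$ with small $\eta$ remains equally close to the manifolds $M(A)$ at every step. We get an infinite sequence of charts on $X$ whose transition maps are close to hyperbolic affine maps. The stable manifold of this sequence is a copy of $\CC^n$.

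Because of the translations by lattice vectors, each transition map has at least $c\lambda^{2n}$ branches, where $c>0$ does not depend on $\lambda$. It follows that the stable manifold meets a transversal $n$-dimensional polydisc in a set which is too large to lie in a hypersurface. This gives Zariski density.

Thus the conclusion holds for a non-empty \emph{open} set of periods. The monodromy orbit of any period satisfying~\eqref{noshort} meets this set, and we conclude by the Global Torelli Theorem.

\subsection{Organization of the paper}
In Section~\ref{sec:boxes} we prove a criterion for the existence of a Zariski dense copy of $\CC^n$ in a complex manifold of dimension $2n$. Section~\ref{sec:flat} deals with the manifolds $M(A)$, and Section~\ref{sec:deform} with their deformations. The main results are proved in Section~\ref{sec:proofs}.

\subsection{Notation}
Throughout the paper $n\ge 2$ is fixed. We let $\|\cdot\|$ be the maximum norm on $\CC^k$, or the associated operator norm, and we let $D\subset\CC^n$ be the open unit polydisc. A family of maps to the fibers of a family of manifolds is \emph{continuous} if it is jointly continuous as a map to the total space. For a quadratic form $q$ we write $q(x,y)$ for the bilinear form such that $q(x,x)=q(x)$.

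\section{Chains of boxes}\label{sec:boxes}
\subsection{Statement of the result}
In this section $X$ is a connected complex manifold of dimension $2n$, $\lambda\ge 100$ is an integer, and
\begin{equation}\label{emme}
m:=(2\lambda)^{2n-2}+1.
\end{equation}
A \emph{box} in $X$ is an injective holomorphic map $\phi\colon 2D\times 2D\to X$.

\begin{dfn}\label{dfn:crossing}
Let $a,b\in\CC^n$ and $t\in\CC$ have norm at most $1/4$, and set
\begin{equation*}
\alpha_0(z,w):=a+z/\lambda,\qquad \beta_0(z,w):=b+tz+w/\lambda.
\end{equation*}
Let $\phi,\phi'$ be boxes in $X$. A \emph{crossing from $\phi$ to $\phi'$ with parameters $(a,b,t)$} is a pair of holomorphic maps $\alpha,\beta\colon D\times D\to D$ such that
\begin{equation}\label{cross}
\phi(z,\beta(z,w))=\phi'(\alpha(z,w),w),
\end{equation}
and such that $\alpha-\alpha_0$, $\beta-\beta_0$, and their partial differentials with respect to $z$ and to $w$, have norm at most $\lambda^{-2}$ everywhere. The crossing is \emph{affine} if $(\alpha,\beta)=(\alpha_0,\beta_0)$.
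\end{dfn}

\begin{dfn}
We write $\phi\rsa\phi'$ if there are $m$ crossings from $\phi$ to $\phi'$, with parameters $(a_j,b_j,t)$ for $1\le j\le m$ (the same $t$ for all $j$), such that $\|b_i-b_j\|\ge 4/\lambda$ for $i\ne j$. A \emph{chain of boxes} is an infinite sequence $\phi_0\rsa\phi_1\rsa\phi_2\rsa\cdots$.
\end{dfn}

\begin{prp}\label{prp:chain}
If $X$ has a chain of boxes $(\phi_k)_{k\ge 0}$, there is a Zariski dense injective holomorphic immersion $\Psi\colon\CC^n\to X$. Moreover $\Psi^{*}\sigma=0$ for every holomorphic $2$-form $\sigma$ on $X$ such that the forms $\phi_k^{*}\sigma$ are bounded on $D\times D$ uniformly in $k$.
\end{prp}

The proof is in Subsection~\ref{subsec:proofchain}.

\subsection{The graph transform}
Let $\cH$ be the set of holomorphic maps $D\to\frac34\ov{D}$. It is complete for the uniform distance. For $h_1,h_2\in\cH$ let
\begin{equation*}
\gap(h_1,h_2):=\inf_{z\in D}\|h_1(z)-h_2(z)\|.
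\end{equation*}

\begin{lmm}\label{lmm:transform}
A crossing from $\phi$ to $\phi'$ with parameters $(a,b,t)$ defines a map $T\colon\cH\to\cH$ with the following properties.
\begin{enumerate}
\item
For $h\in\cH$ there is a holomorphic map $\theta\colon D\to\frac12\ov{D}$ such that
\begin{equation*}
\phi(z,Th(z))=\phi'(\theta(z),h(\theta(z))),\qquad \|d\theta-\lambda^{-1}\Id\|\le 2\lambda^{-2}.
\end{equation*}
\item
$\|Th(z)-b-tz\|\le 1/\lambda$ for all $z\in D$.
\item
$T$ is $(2/\lambda)$-Lipschitz, and $\gap(Th_1,Th_2)\ge\gap(h_1,h_2)/(2\lambda)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The maps $\alpha$ and $\beta$ take values in $\frac12\ov{D}$ and $\frac34\ov{D}$ respectively. By Cauchy's inequality each $h\in\cH$ satisfies $\|dh\|\le 2$ on $\frac12\ov{D}$. Hence, for $z\in D$, the map $w\mapsto h(\alpha(z,w))$ sends $\frac34\ov{D}$ to itself and is $2\lambda^{-2}$-Lipschitz. Let $w(z)$ be its fixed point. It is a uniform limit of iterates, and therefore it is holomorphic in $z$. We set
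\begin{equation*}
Th(z):=\beta(z,w(z)),\qquad \theta(z):=\alpha(z,w(z)).
\end{equation*}
Since $w(z)=h(\theta(z))$, the equality in Item~(1) is a case of~\eqref{cross}. Differentiating the definition of $\theta$ we get
\begin{equation*}
d\theta=\partial_z\alpha+\partial_w\alpha\circ dh\circ d\theta.
\end{equation*}
This gives first that $\|d\theta\|\le 2/\lambda$, and then that $\|d\theta-\lambda^{-1}\Id\|\le\lambda^{-2}+4\lambda^{-3}\le 2\lambda^{-2}$. Item~(2) holds because $3/(4\lambda)+\lambda^{-2}\le 1/\lambda$.

Let $h_1,h_2\in\cH$ and $z\in D$. Let $w_1,w_2$ be the corresponding fixed points, and let $y:=\alpha(z,w_2)$. Then
\begin{align*}
\|(w_1-w_2)-(h_1(y)-h_2(y))\|&\le 2\lambda^{-2}\|w_1-w_2\|,\\
\|(Th_1(z)-Th_2(z))-(w_1-w_2)/\lambda\|&\le\lambda^{-2}\|w_1-w_2\|.
\end{align*}
It follows that
\begin{equation*}
\frac{1}{2\lambda}\|h_1(y)-h_2(y)\|\le\|Th_1(z)-Th_2(z)\|\le\frac{2}{\lambda}\|h_1(y)-h_2(y)\|,
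\end{equation*}
and this proves Item~(3).
\end{proof}

\subsection{Proof of Proposition~\ref{prp:chain}}\label{subsec:proofchain}
Let $T_{k,1},\ldots,T_{k,m}$ be the maps defined by the crossings from $\phi_k$ to $\phi_{k+1}$. They are uniform contractions of the bounded complete space $\cH$. Hence the limits
\begin{equation*}
h_k:=\lim_{l\to\infty}T_{k,1}T_{k+1,1}\cdots T_{l,1}(0)
\end{equation*}
exist, and $h_k=T_{k,1}h_{k+1}$. Let $\psi_k(z):=\phi_k(z,h_k(z))$. This is an injective immersion of $D$. By Lemma~\ref{lmm:transform} there are maps $\theta_k\colon D\to\frac12\ov{D}$ such that
\begin{equation}\label{nested}
\psi_k=\psi_{k+1}\circ\theta_k,\qquad \|d\theta_k\|\le 2/\lambda,\qquad \|(d\theta_k)^{-1}\|\le 2\lambda.
\end{equation}
Each $\theta_k$ is injective, because $D$ is convex and $\|\lambda\, d\theta_k-\Id\|\le 2/\lambda<1$. For $k\le l$ let $\theta_{k,l}:=\theta_{l-1}\circ\cdots\circ\theta_k$, with $\theta_{k,k}=\Id$.

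\subsubsection{Construction of $\Psi$}
Let $z_k:=\theta_{0,k}(0)\in\frac12\ov{D}$, and define $\Phi_{k,l}\colon D\to\CC^n$ by
\begin{equation*}
\Phi_{k,l}(z):=\left(d\theta_{k,l}(z_k)\right)^{-1}\left(\theta_{k,l}(z)-z_l\right).
\end{equation*}
By Cauchy's inequalities there is an absolute constant $c$ such that
\begin{equation*}
\|\theta_l(y)-z_{l+1}-d\theta_l(z_l)(y-z_l)\|\le c\|y-z_l\|^2\qquad\forall y\in D.
\end{equation*}
We apply this to $y=\theta_{k,l}(z)$, for which $\|y-z_l\|\le 2(2/\lambda)^{l-k}$. We get that
\begin{equation*}
\|\Phi_{k,l+1}(z)-\Phi_{k,l}(z)\|\le(2\lambda)^{l+1-k}\cdot 4c\,(2/\lambda)^{2(l-k)}=8c\lambda\,(8/\lambda)^{l-k}.
\end{equation*}
Hence $\Phi_{k,l}$ converges uniformly, for $l\to\infty$, to a holomorphic map $\Phi_k$ which is bounded independently of $k$. We have
\begin{equation*}
\Phi_k(z_k)=0,\qquad d\Phi_k(z_k)=\Id,\qquad \Phi_{k+1}\circ\theta_k=d\theta_k(z_k)\circ\Phi_k.
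\end{equation*}
The map $\Phi_k$ is injective by Hurwitz's theorem, since it is a non-degenerate limit of injective maps. The uniform bound and the inverse function theorem give $r>0$, independent of $k$, such that $\Phi_k(D)\supset rD$.

Let $\Xi_k:=(d\theta_{0,k}(0))^{-1}\circ\Phi_k$. Then $\Xi_k=\Xi_{k+1}\circ\theta_k$ and $\Xi_k(D)\supset r(\lambda/2)^kD$. Thus $\CC^n$ is the increasing union of the sets $\Xi_k(D)$. By~\eqref{nested} the maps $\psi_k\circ\Xi_k^{-1}$ glue to an injective immersion $\Psi\colon\CC^n\to X$, whose image is $\bigcup_k\psi_k(D)$.

\subsubsection{$\Psi$ is Zariski dense}
Let $k\ge 1$. For a word $J=(j_0,\ldots,j_{k-1})\in\{1,\ldots,m\}^k$ set
\begin{equation*}
h_J:=T_{0,j_0}T_{1,j_1}\cdots T_{k-1,j_{k-1}}(h_k).
\end{equation*}
By Item~(1) of Lemma~\ref{lmm:transform} we have $\phi_0(z,h_J(z))\in\psi_k(D)\subset\Psi(\CC^n)$ for all $z\in D$.

Let $J\ne J'$, and let $i$ be the first index such that $j_i\ne j'_i$. By Item~(2) of the lemma, the gap between an element of $T_{i,j_i}(\cH)$ and an element of $T_{i,j'_i}(\cH)$ is at least $2/\lambda$. Applying Item~(3) $i$ times we get that
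\begin{equation}\label{separated}
\gap(h_J,h_{J'})\ge(2/\lambda)(2\lambda)^{-i}\ge(2\lambda)^{-k}.
\end{equation}

Suppose that $\Psi(\CC^n)$ lies in a proper closed analytic subset $Z\subset X$. Since $Z$ has empty interior, there is $z\in D$ such that $\{w\in D\mid\phi_0(z,w)\in Z\}$ is a proper analytic subset of $D$. This subset is contained in an analytic hypersurface $Y\subset D$. By~\eqref{separated}, for every $k$ the set $Y\cap\frac34\ov{D}$ contains $m^k$ points $h_J(z)$ whose mutual distances are at least $(2\lambda)^{-k}$.

The open Euclidean balls of radius $\frac12(2\lambda)^{-k}$ centered at these points are disjoint and lie in $\frac78D$. By Lelong's inequality each of them meets $Y$ in a set of $(2n-2)$-dimensional volume at least $c'(2\lambda)^{-k(2n-2)}$, where $c'>0$ depends only on $n$. Thus
\begin{equation*}
\operatorname{vol}\left(Y\cap\tfrac78D\right)\ge c'\left(\frac{m}{(2\lambda)^{2n-2}}\right)^k\qquad\forall k\ge 1.
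\end{equation*}
The left-hand side is finite, and this contradicts~\eqref{emme}.

\subsubsection{$\Psi$ is isotropic}
Let $\sigma$ be as in the statement. Since $\|dh_l\|\le 2$ on $\frac12\ov{D}$, the forms $\psi_l^{*}\sigma$ are bounded on $\frac12\ov{D}$ uniformly in $l$. We have $\psi_k^{*}\sigma=\theta_{k,l}^{*}\psi_l^{*}\sigma$ for all $l>k$, and $\|d\theta_{k,l}\|\le(2/\lambda)^{l-k}$. Letting $l\to\infty$ we get that $\psi_k^{*}\sigma=0$.
\qed

\subsection{Persistence of crossings}
\begin{lmm}\label{lmm:open}
Let $\cX\to B$ be a holomorphic submersion of relative dimension $2n$. Let $\phi_y,\phi'_y$ be boxes in one and the same fiber of $\cX\to B$, depending continuously on a parameter $y$. Suppose that $\phi_{y_0}\rsa\phi'_{y_0}$ by means of affine crossings. Then $\phi_y\rsa\phi'_y$ for all $y$ close to $y_0$.
\end{lmm}

\begin{proof}
It suffices to deform each of the $m$ crossings without changing its parameters. By analytic continuation, an affine crossing satisfies~\eqref{cross} on $2D\times 2D$. Hence, for $y$ close to $y_0$, the map
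\begin{equation*}
(F_y,G_y)(z,w):=(\phi'_y)^{-1}\left(\phi_y(z,\beta_0(z,w))\right)
\end{equation*}
is defined on $\frac32\ov{D}\times\frac32\ov{D}$, and it converges uniformly to $(\alpha_0(z,w),w)$ for $y\to y_0$. In particular $(z,w)\mapsto(z,G_y(z,w))$ is close to the identity. Thus it has an inverse $(z,w)\mapsto(z,u_y(z,w))$ on $\frac54D\times\frac54D$, and $u_y(z,w)$ converges uniformly to $w$. The maps
\begin{equation*}
\alpha(z,w):=F_y(z,u_y(z,w)),\qquad\beta(z,w):=\beta_0(z,u_y(z,w))
\end{equation*}
satisfy~\eqref{cross} for the boxes $\phi_y,\phi'_y$. By Cauchy's inequalities they converge to $\alpha_0,\beta_0$ in the $C^1$ norm on $D\times D$.
\end{proof}

\section{HK manifolds associated to complex tori}\label{sec:flat}
\subsection{Set up}\label{subsec:setup}
From now on we fix one of the two deformation types. To a $2$-dimensional complex torus $A$ we associate a HK manifold $M(A)$ of that type, see~\cite{Bea}. We also define a finite group $G\subset\GL_n(\ZZ)$, which acts on $A^n$.
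\begin{enumerate}
\item
For Type $K3^{[n]}$ we let $M(A):=\Km(A)^{[n]}$, where $\Km(A)$ is the Kummer surface of $A$. We let $G$ be the group of signed permutations.
\item
For Type $\Kum_n$ we let $M(A):=K_n(A)\subset A^{[n+1]}$. We let $G$ be the group of permutations of $x_1,\ldots,x_n,-(x_1+\cdots+x_n)$.
\end{enumerate}
In both cases every element of $G$ has operator norm at most $n$. Let $(A^n)^{\circ}\subset A^n$ be the open set on which $G$ acts freely. There is a map
\begin{equation*}
\pi\colon(A^n)^{\circ}\longrightarrow M(A)
\end{equation*}
which identifies $(A^n)^{\circ}/G$ with an open subset of $M(A)$. We have an orthogonal decomposition of Hodge structures
\begin{equation}\label{decomp}
H^2(M(A);\QQ)=H^2(A;\QQ)\oplus R.
\end{equation}
On the first summand the BBF form is a fixed positive multiple of the intersection form. The summand $R$ is negative definite and of type $(1,1)$. It has a basis consisting of half the class of the divisor of non-reduced subschemes, which we call $\delta$, and (for Type $K3^{[n]}$ only) of sixteen classes indexed by $A[2]$. All of this works in families and is functorial for isomorphisms of tori.

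Identify $\RR^4$ with $\CC^2$. For $g\in\SL_4(\RR)$ we let
\begin{equation*}
A_g:=\CC^2/g\ZZ^4,\qquad M_g:=M(A_g),\qquad H:=\textstyle\bigwedge^2(\QQ^4)^{\vee}=H^2(A_g;\QQ).
\end{equation*}
By~\eqref{decomp} the lattices $H^2(M_g;\ZZ)$ are all identified with one lattice $L\subset H\oplus R$. We call this the \emph{standard marking} of $M_g$, and we let $q$ be the quadratic form of $L$. We write $x=x_H+x_R$ for the decomposition of $x\in L_{\CC}$. For $\eta\in R_{\CC}$ we let $|\eta|^2:=-q(\eta,\ov{\eta})$.

Let $\sigma_g\in H_{\CC}$ be the class of $dz\wedge dw$. It spans $H^{2,0}(M_g)$. The number
\begin{equation}\label{cizero}
c_0:=q(\re\sigma_g)=q(\im\sigma_g)>0
\end{equation}
does not depend on $g$, because $\det g=1$. An element $\gamma\in\SL_2(\CC)$ induces an isomorphism $M_g\to M_{\gamma g}$ which respects the standard markings, and
\begin{equation}\label{invariant}
\sigma_{\gamma g}=\sigma_g.
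\end{equation}

Let $N:=(n+1)^2$, let $\Gamma(2N)\subset\SL_4(\ZZ)$ be the principal congruence subgroup of level $2N$, and let
\begin{equation*}
\cS:=\SL_4(\RR)/\Gamma(2N).
\end{equation*}
The following depend only on the image $s\in\cS$ of $g$: the lattice $\Lambda_s:=g\ZZ^4$, the torus $A_s:=A_g$, the manifold $M_s:=M_g$, the embedding $R\subset H^2(M_s;\QQ)$, and the point $x_s:=g(1/N,0,0,0)\in A_s$, which has order $N$. Since $N>2n$ and $N>n+n(n+1)/2$, the $N$-torsion point
\begin{equation*}
p_s:=(x_s,2x_s,\ldots,nx_s)\in A_s^n
\end{equation*}
has trivial stabilizer in $G$. For $\gamma\in\SL_2(\CC)$ we have $\gamma p_s=p_{\gamma s}$.

We let $\sys(s)$ be the least norm of a non-zero vector of $\Lambda_s$. By Mahler's criterion the set
\begin{equation*}
\cS(r):=\{s\in\cS\mid\sys(s)\ge r\}
\end{equation*}
is compact for every $r>0$.

\subsection{Recurrence}
For $\lambda\ge 1$ and $t\in\CC$ let $\gamma_{\lambda,t}\in\SL_2(\CC)$ be given by
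\begin{equation*}
\gamma_{\lambda,t}(z,w):=(z/\lambda,\ \lambda(w-tz)).
\end{equation*}

\begin{prp}\label{prp:recur}
There exists $r_0>0$ with the following property. Let $K\subset\cS$ be compact, and let $\lambda$ be large enough (depending on $K$). Then for every $s\in K$ there is $t\in\CC$ such that $|t|\le 1/4$ and $\gamma_{\lambda,t}s\in\cS(2r_0)$.
\end{prp}

We use the following special case of~\cite[Thm.~5.2]{KM}. The ``$(C,\alpha)$-good'' hypothesis of that theorem holds, with uniform constants, for polynomials of bounded degree; see~\cite{KM,BKM}. We denote Euclidean norms by $|\cdot|$.

\begin{thm}[Kleinbock-Margulis]\label{thm:km}
There are absolute constants $C,\nu>0$ such that the following holds. Let $\Delta\subset\RR^2$ be a disc, and let $F\colon\RR^2\to\SL_4(\RR)$ be a map whose entries are affine functions. Suppose that $\sup_{t\in\Delta}|F(t)\xi|\ge 1$ for every non-zero decomposable $\xi\in\bigwedge^j\ZZ^4$, $1\le j\le 4$. Then, for $0<r<1$, the set of $t\in\Delta$ such that $F(t)\ZZ^4$ contains a non-zero vector of norm less than $r$ has area at most $Cr^{\nu}\operatorname{area}(\Delta)$.
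\end{thm}

\begin{proof}[Proof of Proposition~\ref{prp:recur}]
Let $\Delta:=\{|t|<1/4\}$. We claim that there is $c>0$ such that
\begin{equation}\label{expand}
\sup_{t\in\Delta}|\gamma_{\lambda,t}\xi|\ge c\lambda|\xi|
\end{equation}
for all $\lambda>1$ and all decomposable $\xi\in\bigwedge^j\RR^4$, $1\le j\le 3$.

We have $\gamma_{\lambda,t}=\gamma_{\lambda,0}\gamma_{1,t}$. The largest eigenvalue of $\gamma_{\lambda,0}$ on $\bigwedge^j\RR^4$ is $\lambda,\lambda^2,\lambda$ for $j=1,2,3$ respectively. Let $P$ be the orthogonal projection to its eigenspace; it does not depend on $\lambda$. Let $\xi\ne 0$ represent the real subspace $V\subset\CC^2$. Then $P\gamma_{1,t}\xi\ne 0$ if and only if the restriction to $V$ of $(z,w)\mapsto w-tz$ has real rank $\min\{j,2\}$. This holds for some $t\in\Delta$. In fact, if $j\le 2$ the complex lines which meet $V$ non-trivially form a point or a circle in $\PP^1$, and if $j=3$ we apply this to a plane contained in $V$. Since Grassmannians are compact, $\sup_{t\in\Delta}|P\gamma_{1,t}\xi|\ge c|\xi|$ for some $c>0$, and~\eqref{expand} follows.

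Choose $0<r_0<1/2$ such that $C(2r_0)^{\nu}<1$. Let $\widetilde K\subset\SL_4(\RR)$ be a compact set whose image contains $K$. The numbers $|g\xi|$, for $g\in\widetilde K$ and $0\ne\xi\in\bigwedge^j\ZZ^4$, have a positive lower bound. By~\eqref{expand}, if $\lambda$ is large then $F(t):=\gamma_{\lambda,t}g$ satisfies the hypothesis of Theorem~\ref{thm:km} for all $g\in\widetilde K$ (for $j=4$ because $\det F=1$). We conclude by applying the theorem with $r=2r_0$.
\end{proof}

\subsection{Linear boxes}\label{subsec:linear}
We now fix the constants. Let $r_0$ be as in Proposition~\ref{prp:recur}, and let
\begin{equation*}
\rho:=\frac{r_0}{4(n+1)N}.
\end{equation*}
Next choose an integer $\lambda\ge 100$ such that Proposition~\ref{prp:recur} holds for $K=\cS(r_0)$, and such that
\begin{equation}\label{lambdabig}
\left(\pi^2(\rho/8)^4\lambda^2\right)^n\ge(2\lambda)^{2n-2}+1=m.
\end{equation}
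This is possible because $\rho$ does not depend on $\lambda$.

We identify $(z,w)\in\CC^n\times\CC^n$ with $((z_1,w_1),\ldots,(z_n,w_n))\in(\CC^2)^n$. For $s\in\cS(r_0)$ let
\begin{equation*}
\phi_s(z,w):=\pi\left(p_s+\rho\cdot(z,w)\right)\in M_s.
\end{equation*}

\begin{lmm}\label{lmm:embed}
The map $\phi_s$ is defined and injective on $4D\times 4D$.
\end{lmm}

\begin{proof}
Suppose that $\tau(p_s+\rho\xi)=p_s+\rho\xi'$, where $\tau\in G$ and $\xi,\xi'\in 4D\times 4D$. We must show that $\tau=1$ and $\xi=\xi'$. The vector $\rho(\xi'-\tau\xi)$ represents the $N$-torsion point $\tau p_s-p_s$, and its norm is less than $4(n+1)\rho=r_0/N$. Hence it is zero. Thus $\tau p_s=p_s$, so that $\tau=1$ and $\xi=\xi'$.
\end{proof}

We use the same symbol for the box obtained by restricting $\phi_s$ to $2D\times 2D$.

\begin{prp}\label{prp:flat}
Let $s\in\cS(r_0)$ and $|t|\le 1/4$. Let $\gamma:=\gamma_{\lambda,t}$, and suppose that $\gamma s\in\cS(r_0)$. Identify $M_s$ with $M_{\gamma s}$ by means of $\gamma$. Then $\phi_s\rsa\phi_{\gamma s}$ by means of affine crossings.
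\end{prp}

\begin{proof}
Let $a,b\in\frac14\ov{D}$ be such that $\rho\cdot(a,-\lambda b)\in\Lambda_{\gamma s}^n$. Then in $A^n_{\gamma s}$ we have
\begin{equation*}
\gamma\left(p_s+\rho\cdot(z,\,b+tz+w/\lambda)\right)=p_{\gamma s}+\rho\cdot(z/\lambda,\,\lambda b+w)=p_{\gamma s}+\rho\cdot(a+z/\lambda,\,w).
\end{equation*}
Hence there is an affine crossing with parameters $(a,b,t)$.

Let us count the pairs $(a,b)$. The bidisc $\{|z|\le\rho/8,\ |w|\le\lambda\rho/8\}\subset\CC^2$ has volume $V:=\pi^2(\rho/8)^4\lambda^2$. Since $\Lambda_{\gamma s}$ has covolume $1$, some translate of this bidisc contains at least $V$ lattice points. Subtracting one of them from all of them we get at least $V$ lattice points in $\{|z|\le\rho/4,\ |w|\le\lambda\rho/4\}$. Thus there are at least $V^n$ pairs $(a,b)$, and $V^n\ge m$ by~\eqref{lambdabig}.

Lastly let $(a,b)\ne(a',b')$ be two such pairs. The vector $\rho\cdot(a-a',\lambda(b'-b))$ has norm at least $r_0$, while $\rho\|a-a'\|<r_0$. Hence $\|b-b'\|\ge r_0/(\rho\lambda)\ge 4/\lambda$.
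\end{proof}

\section{Deformations of the manifolds $M(A)$}\label{sec:deform}
\subsection{Main result}
Since $\SL_4(\RR)$ is connected, the manifolds $M_g$ with their standard markings belong to a single connected component $\gM$ of the moduli space of $L$-marked HK manifolds. We view the period domain as the space $\Omega$ of oriented positive definite planes in $L_{\RR}$.

Let $g\in\SL_4(\RR)$, and let $\eta\in R_{\CC}$ be such that $|\eta|^2<c_0$. We let $\Pi(g,\eta)\in\Omega$ be the plane with oriented basis
\begin{equation*}
\re(\sigma_g+\eta),\quad\im(\sigma_g+\eta).
\end{equation*}
(This basis need not be orthogonal.) Thus $\Pi(g,0)$ is the period of $M_g$. By~\eqref{invariant} we have
\begin{equation}\label{sameeta}
\Pi(\gamma g,\eta)=\Pi(g,\eta)\qquad\forall\gamma\in\SL_2(\CC).
\end{equation}

\begin{prp}\label{prp:near}
There exists $\epsilon_0>0$ with the following property. If $g\in\SL_4(\RR)$ and $|\eta|<\epsilon_0$, then $\Pi(g,\eta)$ is the period of a marked manifold $X'$ in $\gM$ which admits a map $\Psi\colon\CC^n\to X'$ satisfying Items~(1), (2), (3) of Theorem~\ref{thm:lagr}.
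\end{prp}

The proof is in Subsection~\ref{subsec:proofnear}.

\subsection{Charts}
We recall the following facts, see~\cite{Bea} and~\cite[Sect.~1]{Huy}. The Kuranishi family $\cX\to B$ of a HK manifold has smooth base. If $B$ is small enough, then all fibers are HK manifolds, the family is a universal deformation of each of them, and the period map is an open embedding (Local Torelli).

\begin{dfn}\label{dfn:chart}
A \emph{chart} consists of an open set $U\subset\cS$ contained in $\cS(r_0)$, an open ball $E\subset R_{\CC}$ centered at $0$, a Kuranishi family $\cX\to B$ as above with $B$ a ball, and a continuous map $\kappa\colon U\times E\to B$, together with the following data. Here $X(s,\eta)$ is the fiber over $\kappa(s,\eta)$.
\begin{enumerate}
\item[(a)]
A continuous family of isomorphisms $M_s\cong X(s,0)$, for $s\in U$, with the following property. Let $g\in\SL_4(\RR)$ lift $s$, and mark $\cX$ by parallel transport of the standard marking of $M_g$. Then $X(s,\eta)$ has period $\Pi(g,\eta)$.
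\item[(b)]
A continuous family of boxes $\phi(s,\eta)$ in $X(s,\eta)$ such that $\phi(s,0)=\phi_s$.
\end{enumerate}
\end{dfn}

\begin{lmm}\label{lmm:charts}
If $\sys(s_0)>r_0$, there is a chart such that $s_0\in U$.
\end{lmm}

\begin{proof}
Let $\cX\to B$ be the Kuranishi family of $M_{s_0}$. Near $s_0$ the tori $A_s$ are induced, by a continuous map, from the Kuranishi family of the torus $A_{s_0}$ with its origin. Applying the construction $M(-)$ to that family we get, for $s$ in a neighborhood $U$ of $s_0$, a continuous map $s\mapsto\kappa(s,0)\in B$ and isomorphisms $M_s\cong X(s,0)$. By Local Torelli, for $U$ and $E$ small there is a unique extension $\kappa$ with the periods prescribed in~(a). The prescription does not depend on the lift $g$, because the class of $dz\wedge dw$ and the embedding of $R$ in $H^2(M_s;\CC)$ depend only on $s$.

By Lemma~\ref{lmm:embed} the set $V:=\phi_{s_0}(4D\times 4D)$ is a locally closed Stein submanifold of $\cX$. By~\cite{Siu} it is closed in a Stein open subset of $\cX$, and hence the components of $\phi_{s_0}^{-1}$ extend to that open set. Together with the projection to $B$, they define an isomorphism from a neighborhood of $\phi_{s_0}(3\ov{D}\times 3\ov{D})$ onto an open subset of $\CC^{2n}\times B$. Thus, for $b$ close to $\kappa(s_0,0)$, there are open embeddings
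\begin{equation*}
\Theta_b\colon 3D\times 3D\longrightarrow X_b
\end{equation*}
which depend holomorphically on $b$, and such that $\Theta_{\kappa(s_0,0)}=\phi_{s_0}$. After shrinking $U$ and $E$ we may assume that $\Theta_{\kappa(s,\eta)}$ is always defined, and that $\phi_s(2D\times 2D)$ lies in the image of $\Theta_{\kappa(s,0)}$. We set
\begin{equation*}
\phi(s,\eta):=\Theta_{\kappa(s,\eta)}\circ\Theta_{\kappa(s,0)}^{-1}\circ\phi_s.\qedhere
\end{equation*}
\end{proof}

When several charts are in play we distinguish them by subscripts. The point of the next lemma is that the same $\eta$ appears on both sides.

\begin{lmm}\label{lmm:transition}
Consider two charts. Let $s\in U_1$, $|t|\le 1/4$ and $\gamma:=\gamma_{\lambda,t}$, and suppose that $\gamma s\in U_2$. Then for all $(s',\eta)$ in a neighborhood of $(s,0)$ there is an isomorphism
\begin{equation*}
X_1(s',\eta)\cong X_2(\gamma s',\eta)
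\end{equation*}
under which $\phi_1(s',\eta)\rsa\phi_2(\gamma s',\eta)$.
\end{lmm}

\begin{proof}
Consider the isomorphism
\begin{equation*}
X_1(s,0)\cong M_s\overset{\gamma}{\longrightarrow}M_{\gamma s}\cong X_2(\gamma s,0).
\end{equation*}
By universality it extends to an isomorphism between $\cX_1$ and $\cX_2$ over neighborhoods of $\kappa_1(s,0)$ and $\kappa_2(\gamma s,0)$. Let $f$ be the induced isomorphism between these neighborhoods.

Choose a lift $g$ of $s$. Mark $\cX_1$ and $\cX_2$ by parallel transport from $M_g$ and $M_{\gamma g}$ respectively. Since $\gamma$ respects the standard markings, $f$ commutes with the period maps. Let $g'$ be close to $g$, and let $s'$ be its image in $\cS$. The periods of $X_1(s',\eta)$ and $X_2(\gamma s',\eta)$ are $\Pi(g',\eta)$ and $\Pi(\gamma g',\eta)$, and they are equal by~\eqref{sameeta}. By Local Torelli it follows that
\begin{equation*}
f(\kappa_1(s',\eta))=\kappa_2(\gamma s',\eta)
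\end{equation*}
for $(s',\eta)$ close to $(s,0)$. This gives the required isomorphisms. Through them we view $\phi_1(s',\eta)$ and $\phi_2(\gamma s',\eta)$ as two continuous families of boxes in the fibers of $\cX_1$. For $(s',\eta)=(s,0)$ they are the boxes $\phi_s$ and $\phi_{\gamma s}$. We conclude by Proposition~\ref{prp:flat} and Lemma~\ref{lmm:open}.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:near}}\label{subsec:proofnear}
By Lemma~\ref{lmm:charts} there are finitely many charts, and compact sets $K_i\subset U_i$, such that the interiors of the $K_i$ cover $\cS(2r_0)$.

Let $s\in K_i$. Since $K_i\subset\cS(r_0)$, our choice of $\lambda$ gives $t$ with $|t|\le 1/4$, and an index $j$, such that $\gamma_{\lambda,t}s$ lies in the interior of $K_j$. For $(s',\eta)$ in a neighborhood of $(s,0)$ we have $\gamma_{\lambda,t}s'\in K_j$, and the conclusion of Lemma~\ref{lmm:transition} holds for the charts $i$ and $j$. Finitely many of these neighborhoods cover $K_i\times\{0\}$. Hence there is $\epsilon_0>0$, smaller than the radii of all the $E_i$, such that the following holds.
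\begin{enumerate}
\item[$(*)$]
Let $|\eta|<\epsilon_0$ and $s\in K_i$. There exist $j$, a point $s^{+}\in K_j$, and an isomorphism $X_i(s,\eta)\cong X_j(s^{+},\eta)$ under which $\phi_i(s,\eta)\rsa\phi_j(s^{+},\eta)$.
\end{enumerate}

Now let $g\in\SL_4(\RR)$ and $|\eta|<\epsilon_0$. Applying Proposition~\ref{prp:recur} to a one-point set we find $\gamma\in\SL_2(\CC)$ such that the image of $\gamma g$ belongs to $\cS(2r_0)$. By~\eqref{sameeta} we may replace $g$ by $\gamma g$. Thus we assume that the image $s_0$ of $g$ lies in some $K_{i_0}$. Let
\begin{equation*}
X':=X_{i_0}(s_0,\eta).
\end{equation*}
With the marking transported from $M_g$, it belongs to $\gM$ and has period $\Pi(g,\eta)$.

Applying $(*)$ repeatedly we get points $s_k\in K_{i_k}$ and isomorphisms $X'\cong X_{i_k}(s_k,\eta)$, for all $k\ge 0$, such that the boxes $\phi_k:=\phi_{i_k}(s_k,\eta)$ form a chain in $X'$.

Normalize holomorphic symplectic forms by $\int(\sigma\wedge\ov{\sigma})^n=1$. This determines them up to a scalar of absolute value $1$. The maximum on $\ov{D}\times\ov{D}$ of the norm of $\phi_i(s,\eta)^{*}\sigma$ is a continuous function of $s$, and hence it is bounded on each of the finitely many $K_i$. Thus the forms $\phi_k^{*}\sigma$ are uniformly bounded on $D\times D$. Proposition~\ref{prp:chain} gives the map $\Psi$.
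\qed

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Monodromy and orbit closures}
Let $\Gamma$ be the group of isometries of $L$ which act trivially on $L^{\vee}/L$ and lie in the identity component of $O(L_{\RR})$. It has finite index in $O(L)$. We use the three results below.

\begin{thm}[Markman~\cite{Mar11,Mar23}]\label{thm:mon}
For Types $K3^{[n]}$ and $\Kum_n$ every element of $\Gamma$ is a monodromy operator. In other words, changing markings by an element of $\Gamma$ preserves $\gM$.
\end{thm}

\begin{thm}[Global Torelli~\cite{Ver13,Huy}, see also~\cite{Mar11}]\label{thm:torelli}
Two marked manifolds in $\gM$ which have the same period are bimeromorphic.
\end{thm}

\begin{thm}[Verbitsky~\cite{Ver15,Ver17}, see also~\cite{BL}]\label{thm:orbits}
Let $L$ be a lattice of signature $(3,b-3)$ with $b\ge 5$, let $\Gamma\subset O(L)$ be a subgroup of finite index, and let $\Pi\in\Omega$.
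\begin{enumerate}
\item
If $\Pi\cap L=0$, then $\Gamma\cdot\Pi$ is dense in $\Omega$.
\item
If $\Pi\cap L=\ZZ v$ with $v\ne 0$, then the closure of $\Gamma\cdot\Pi$ contains every $\Pi'\in\Omega$ such that $v\in\Pi'$.
\end{enumerate}
\end{thm}

\subsection{Sublattices of rank at most $2$}
The next result is a variant of Eichler's criterion, compare~\cite[Sect.~3]{GHS}.

\begin{lmm}\label{lmm:eichler}
There is a constant $B_1>0$ with the following property. Let $r\in\{1,2\}$, and let $v_1,\ldots,v_r$ be a basis of a primitive sublattice of $L$. Then there is $\mu\in\Gamma$ such that $|(\mu v_i)_R|^2\le B_1$ for all $i$.
\end{lmm}

\begin{proof}
We have $L=L_1\oplus\ZZ\delta$, where $L_1$ is the even unimodular lattice $H^2(\Km(A);\ZZ)$ or $H^2(A;\ZZ)$, and $H\subset L_1\otimes\QQ$. The space $H$ contains an isotropic subspace of dimension $3$. Let $e_1,e_2,e_3$ be a basis of its intersection with $L_1$. Since $L_1$ is even and unimodular there is an orthogonal decomposition
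\begin{equation*}
L=P_1\oplus P_2\oplus P_3\oplus L_2\oplus\ZZ\delta,
\end{equation*}
where $L_2$ is unimodular (possibly zero), and $P_i=\ZZ e_i+\ZZ f_i$ with $q(f_i)=0$ and $q(e_i,f_i)=1$. Let $d:=-q(\delta)$, so that $dL^{\vee}\subset L$. Since $(e_i)_R=0$, it suffices to move the $v_i$ into a fixed finite set modulo $\ZZ e_1+\ZZ e_2$.

We use two kinds of elements of $\Gamma$. First, for $i\ne j$ we identify $P_i\oplus P_j$ with the lattice of integral $2\times 2$ matrices, in such a way that $P_j$ consists of the diagonal ones. By the theory of elementary divisors, the action of $\SL_2(\ZZ)\times\SL_2(\ZZ)$ moves any vector of $P_i\oplus P_j$ into $P_j$. Secondly, for $e\in\{e_i,f_i\}$ and $a\in P_i^{\bot}$ we have the transvection
\begin{equation*}
\mathsf{t}_{e,a}(x):=x-q(a,x)e+q(e,x)a-\tfrac12q(a)q(e,x)e.
\end{equation*}

We start with $v_1$. Let $d_1>0$ generate the ideal $q(v_1,L)$. Then $d_1$ divides $d$, because $v_1$ is primitive. Acting on $P_1\oplus P_3$ we may assume that $v_1\bot P_1$. Choose $a\in P_1^{\bot}$ such that $q(a,v_1)=-d_1$. Then $\mathsf{t}_{f_1,a}$ adds $d_1f_1$ to $v_1$. After this, for $a'\in P_1^{\bot}$, the transvection $\mathsf{t}_{e_1,a'}$ adds $d_1a'$ to $v_1$ modulo $\ZZ e_1$. The component of $v_1$ in the unimodular lattice $P_2\oplus P_3\oplus L_2$ is divisible by $d_1$. Hence we may assume that
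\begin{equation}\label{normalform}
v_1=d_1f_1+c\delta+ke_1,\qquad 0\le c<d_1,\quad k\in\ZZ.
\end{equation}
This settles the case $r=1$.

Let $r=2$. All the isometries that follow fix $v_1$. By primitivity there is an element of $L^{\vee}$ which takes the value $0$ on $v_1$ and the value $1$ on $v_2$. Hence the ideal $q(v_2,v_1^{\bot})$ is generated by a positive divisor $d_2$ of $d$. Acting on $P_2\oplus P_3$ we may assume that $v_2\bot P_2$. Let $Q:=v_1^{\bot}\cap P_2^{\bot}$. There is $a\in Q$ such that $q(a,v_2)=-d_2$, and $\mathsf{t}_{f_2,a}$ adds $d_2f_2$ to $v_2$. After this, for $a'\in Q$, the transvection $\mathsf{t}_{e_2,a'}$ adds $d_2a'$ to $v_2$ modulo $\ZZ e_2$. If $y\in P_2^{\bot}$ then $d_1y-q(y,v_1)e_1\in Q$, and therefore
\begin{equation*}
d^2P_2^{\bot}\subset d_2Q+\ZZ e_1.
\end{equation*}
Thus we may arrange that $v_2\equiv d_2f_2+y$ modulo $\ZZ e_1+\ZZ e_2$, where $y$ belongs to a fixed set of representatives of $P_2^{\bot}/d^2P_2^{\bot}$.
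\end{proof}

\subsection{The proof of Theorem~\ref{thm:lagr}}
Let $c_0$, $\epsilon_0$, $B_1$ be as in~\eqref{cizero}, Proposition~\ref{prp:near} and Lemma~\ref{lmm:eichler}. Let $\epsilon:=\epsilon_0^2/(2c_0)$, and let
\begin{equation*}
\cV:=\{\Pi\in\Omega\mid |x_R|^2<\epsilon\,q(x)\ \text{ for all }\ 0\ne x\in\Pi\}.
\end{equation*}
This is a non-empty open subset of $\Omega$. We choose $C_n\ge 4B_1/\epsilon$, for both deformation types.

\subsubsection{Planes in $\cV$}
We claim that every $\Pi\in\cV$ is equal to $\Pi(g,\eta)$ for some $g$ and some $\eta$ with $|\eta|<\epsilon_0$. Since $q(x_H)=q(x)+|x_R|^2$, the projection maps $\Pi$ isomorphically onto a positive definite plane in $H_{\RR}$. Choose an oriented basis $x,y$ of $\Pi$ such that $x_H,y_H$ are orthogonal and have square $c_0$. The group $\SL_4(\RR)$ maps onto the identity component of $O(H_{\RR})\cong O(3,3)$, and the latter acts transitively on such pairs of vectors. Hence $x_H+iy_H=\sigma_g$ for some $g$. Let $\eta:=x_R+iy_R$. Then $\Pi=\Pi(g,\eta)$ and
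\begin{equation*}
|\eta|^2<\epsilon\,(q(x)+q(y))\le 2c_0\epsilon=\epsilon_0^2.
\end{equation*}

\subsubsection{Orbits which meet $\cV$}
Let $X$ satisfy~\eqref{noshort}. Choose a marking for which $X$ belongs to $\gM$, and let $\Pi\in\Omega$ be its period. We claim that $\Gamma\cdot\Pi$ meets $\cV$. There are three cases, according to the rank of the primitive sublattice $\Pi\cap L$.

If the rank is $0$, the claim follows from Item~(1) of Theorem~\ref{thm:orbits}.

Suppose that $\Pi\cap L=\ZZ v$, with $q(v)>C_n$. By Lemma~\ref{lmm:eichler} we may assume that $|v_R|^2\le B_1$. Since $H$ has signature $(3,3)$, there is $w\in H_{\RR}$ such that $q(w)>0$ and $q(v,w)=0$. Let $\Pi'$ be the plane with oriented basis $v,w$. For $0\ne x\in\Pi'$ we have
\begin{equation*}
|x_R|^2/q(x)\le|v_R|^2/q(v)<\epsilon.
\end{equation*}
Thus $\Pi'\in\cV$. By Item~(2) of Theorem~\ref{thm:orbits} the plane $\Pi'$ is in the closure of $\Gamma\cdot\Pi$. The claim follows because $\cV$ is open.

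Suppose that the rank is $2$. Let $v_1,v_2$ be a reduced basis of $\Pi\cap L$, so that $2|q(v_1,v_2)|\le q(v_1)\le q(v_2)$ and $q(v_1)>C_n$. By Lemma~\ref{lmm:eichler} we may assume that $|(v_i)_R|^2\le B_1$. For $0\ne x=x_1v_1+x_2v_2\in\Pi$ we have
\begin{equation*}
q(x)>\tfrac12C_n(x_1^2+x_2^2),\qquad |x_R|^2\le 2B_1(x_1^2+x_2^2).
\end{equation*}
Hence $\Pi\in\cV$. The claim is proved.

\subsubsection{Conclusion}
By Theorem~\ref{thm:mon} and the two claims, $X$ has a marking for which it belongs to $\gM$ and has period $\Pi(g,\eta)$ with $|\eta|<\epsilon_0$. Let $X'$ and $\Psi$ be given by Proposition~\ref{prp:near}. By Theorem~\ref{thm:torelli} the manifold $X'$ is bimeromorphic to $X$.

Suppose that $X$ is projective of Picard number $1$. Then $X'$ is K\"ahler and Moishezon, and hence projective. A birational map between $X$ and $X'$ is an isomorphism in codimension $1$, so it matches the ample generators of the Picard groups. Therefore it is an isomorphism.
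\qed

\begin{rmk}\label{rmk:divone}
Hypothesis~\eqref{noshort} has been used only to show that $\Gamma\cdot\Pi$ meets $\cV$. This may happen even if~\eqref{noshort} fails. For instance, let $X$ be of Type $\Kum_n$, and suppose that $\Pi\cap L=\ZZ v$ where $q(v,L)=\ZZ$. By~\eqref{normalform} we may assume that $v\in P_1\subset H$, so that $v_R=0$. Hence the conclusions of Theorems~\ref{thm:curve} and~\ref{thm:lagr} hold for $X$ whatever the value of $q(v)$.
\end{rmk}

\subsection{The proof of Theorem~\ref{thm:curve}}
Let $X'$ and $\Psi$ be as in Theorem~\ref{thm:lagr}. Entire functions may take arbitrary values at the positive integers, and hence there is a holomorphic map $u\colon\CC\to\CC^n$ with dense image. Then $\Psi\circ u$ is a Zariski dense entire curve in $X'$. Let $f\colon X'\dashrightarrow X$ be a bimeromorphic map. The curve $\Psi\circ u$ meets the open set on which $f$ is an isomorphism. Thus $f\circ\Psi\circ u$ is a meromorphic map from $\CC$ to the compact manifold $X$, and hence it is holomorphic. It is Zariski dense because $\Psi\circ u$ is.
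\qed

\subsection{The proof of Corollary~\ref{crl:families}}
Let $B_0$ be the set of $b\in B$ such that~\eqref{noshort} fails for $X_b$. We work near a point of $B$, where we fix a marking, and we let $\Pi_b$ be the period of $X_b$. For $b$ in a compact neighborhood, the discs $\{x\in\Pi_b\mid q(x)\le C_n\}$ lie in a compact subset of $L_{\RR}$, which contains finitely many vectors of $L$. Hence $B_0$ is locally a finite union of closed real analytic sets
\begin{equation*}
B_v:=\{b\mid v\in\Pi_b\},\qquad v\in L,\quad q(v)>0.
\end{equation*}
Suppose that $B_v$ contains a non-empty connected open set. On that set let $\sigma_b$ be the generator of $H^{2,0}(X_b)$ whose real part is $v$. It is characterized by the equation $q(\sigma_b,v)=q(v)$, and hence it depends holomorphically on $b$. A holomorphic map with constant real part is constant. Thus the period map is constant on an open set, and therefore on all of $B$. This contradicts the hypothesis.
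\qed

\begin{thebibliography}{BKM01}

\bibitem[BL21]{BL}
B.~Bakker and C.~Lehn, \emph{A global Torelli theorem for singular symplectic varieties}, J.~Eur. Math. Soc. \textbf{23} (2021).

\bibitem[Bea83]{Bea}
A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J.~Differential Geom. \textbf{18} (1983).

\bibitem[BKM01]{BKM}
V.~Bernik, D.~Kleinbock and G.~Margulis, \emph{Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions}, Int. Math. Res. Not. (2001).

\bibitem[BD96]{BD}
C.~Bonatti and L.~D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

\bibitem[BuL00]{BuLu}
G.~Buzzard and S.~Lu, \emph{Algebraic surfaces holomorphically dominable by $\CC^2$}, Invent. Math. \textbf{139} (2000).

\bibitem[Cam92]{Cam92}
F.~Campana, \emph{An application of twistor theory to the nonhyperbolicity of certain compact symplectic K\"ahler manifolds}, J.~Reine Angew. Math. \textbf{425} (1992).

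\bibitem[Cam04]{Cam04}
F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[Can01]{Can}
S.~Cantat, \emph{Dynamique des automorphismes des surfaces $K3$}, Acta Math. \textbf{187} (2001).

\bibitem[Fil]{Fil}
S.~Filip, \emph{An introduction to $K3$ surfaces and their dynamics}, lecture notes.

\bibitem[GHS09]{GHS}
V.~Gritsenko, K.~Hulek and G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J.~Algebra \textbf{322} (2009).

\bibitem[HOV95]{HOV}
J.~Hubbard and R.~Oberste-Vorth, \emph{H\'enon mappings in the complex domain II: projective and inductive limits of polynomials}, Real and complex dynamical systems, Kluwer, 1995.

\bibitem[Huy99]{Huy}
D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999); erratum, ibid.~\textbf{152} (2003).

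\bibitem[KL]{KL}
L.~Kamenova and C.~Lehn, \emph{Non-hyperbolicity of holomorphic symplectic varieties}, preprint, 2022.

\bibitem[KLV14]{KLV}
L.~Kamenova, S.~Lu and M.~Verbitsky, \emph{Kobayashi pseudometric on hyperk\"ahler manifolds}, J.~London Math. Soc. \textbf{90} (2014).

\bibitem[KM98]{KM}
D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[Mar11]{Mar11}
E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Complex and differential geometry, Springer Proc. Math. \textbf{8}, 2011.

\bibitem[Mar23]{Mar23}
E.~Markman, \emph{The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians}, J.~Eur. Math. Soc. \textbf{25} (2023).

\bibitem[OAI26]{OAI}
OpenAI, \emph{Every complex $K3$ surface is Oka}, preprint, September 2026, \texttt{github.com/openai/math}.

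\bibitem[RR88]{RR}
J.-P.~Rosay and W.~Rudin, \emph{Holomorphic maps from $\CC^n$ to $\CC^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988).

\bibitem[Siu76]{Siu}
Y.-T.~Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976).

\bibitem[Ver13]{Ver13}
M.~Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math.~J. \textbf{162} (2013); errata, ibid.~\textbf{169} (2020).

\bibitem[Ver15]{Ver15}
M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. \textbf{215} (2015).

\bibitem[Ver17]{Ver17}
M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds: an erratum}, arXiv:1708.05802.

\bibitem[Wol05]{Wold}
E.~F.~Wold, \emph{Fatou-Bieberbach domains}, Internat. J.~Math. \textbf{16} (2005).

\end{thebibliography}
\end{document}
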